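\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Pp}{\mathbb P}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\dg}{\partial_\infty\Gamma}
\newcommand{\calX}{\mathcal X}
\newcommand{\calL}{\mathcal L}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\df}{\operatorname{def}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\title[Thurston's ball theorem for Hitchin components]{The length spectrum compactification of the Hitchin component is a closed ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
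We show that, for every $d$ and every closed surface of genus at least two, the Weyl chamber length compactification of the $\PSL(d,\R)$-Hitchin component is a closed ball, as Thurston proved for $d=2$. We first show that the finer compactification by projective cross ratios is a closed ball, bounded by a piecewise linear sphere of higher laminations. We then show that the higher laminations with a given length spectrum form a contractible set, which need not be a point.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Thurston compactified the Teichm\"uller space of a closed surface $\Sigma$ by recording the lengths of closed geodesics up to scale. He proved that the result is a closed ball, bounded by the piecewise linear sphere of projective measured laminations \cite{FLP}. His classification of mapping classes, and much of the later study of degenerating hyperbolic structures, start from this theorem.

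The Hitchin component $\Hit_d$ of representations of $\G=\pi_1(\Sigma)$ in $\PSL(d,\R)$ is the basic example of a higher rank Teichm\"uller space. It is an open cell of dimension $N=|\chi(\Sigma)|(d^2-1)$ \cite{Hit}. If $\lambda_1>\dots>\lambda_d$ are the eigenvalues of $\rho(\g)$, the role of the hyperbolic length is played by the numbers
$$\omega_k(\g)=\log(\lambda_1\cdots\lambda_k),\qquad 1\le k\le d-1.$$
Parreau \cite{Par} defined the \emph{Weyl chamber length compactification} by recording these numbers up to scale. Its boundary points come from actions on Euclidean buildings, and much is known about them individually \cite{BIPP1,BIPP3,Reid}. The construction does not, however, tell us what the compactification is as a topological space. See \cite{Wie,BIPP2} for the place of this problem in higher Teichm\"uller theory.

In this paper we prove that Thurston's theorem holds in every rank.

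\begin{thm}\label{t.ball}
For every $d\ge2$ and every closed oriented surface of genus at least two, the Weyl chamber length compactification of $\Hit_d$ is homeomorphic to a closed ball of dimension $N$, with interior $\Hit_d$.
\end{thm}

The proof also provides a higher rank version of the space of measured laminations, which we describe next.

\subsection*{Cross ratios and higher laminations}
Let $\Lambda\subset\dg$ be the set of points with trivial stabilizer. We write multisets multiplicatively. The boundary curve $\xi$ of a Hitchin representation $\rho$ defines a function on multisets of size $d$,
$$p_\rho(x_1^{k_1}\cdots x_m^{k_m})=\log\big|v_{x_1}^{k_1}\wedge\dots\wedge v_{x_m}^{k_m}\big|,$$
where $v_x^k$ is a chosen generator of $\bigwedge^k\xi^k(x)$. For any function $p$ on such multisets, any multiset $S$ of size $d-2$ and distinct points $x,y,z,w$, set
$$[x,y|z,w]_S=p(Sxz)+p(Syw)-p(Sxw)-p(Syz).$$
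We call these numbers the \emph{cross ratios} of $p$. For $p_\rho$ they are logarithms of absolute values of projective cross ratios in pencils of hyperplanes, and do not depend on the $v_x^k$.

\begin{defn}
A \emph{higher lamination} is a real function $p$ on the multisets of size $d$ in $\Lambda$ whose cross ratios are $\G$-invariant and such that
$$p(Sxz)+p(Syw)=\max\{p(Sxy)+p(Szw),\ p(Sxw)+p(Syz)\}$$
for all $S$ and all cyclically ordered $(x,y,z,w)$. Functions with the same cross ratios are identified. We denote by $\calL_d$ the space of higher laminations, with the topology of convergence of each cross ratio.
\end{defn}

\begin{thm}\label{t.lam}
The projectivized cross ratios at points of $\Lambda$ embed $\Hit_d$ in a projective space. The closure of the image is a closed ball with interior $\Hit_d$ and boundary $\Pp\calL_d$. Moreover:
\begin{enumerate}
\item Each $p\in\calL_d$ has periods $\omega_k(\g)$. If $t_n\to0$ and $t_np_{\rho_n}\to p$, then the lengths of $\rho_n$, multiplied by $t_n$, converge to the periods of $p$.
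\item There is a homogeneous homeomorphism $\calL_d\cong\R^N$ under which all periods, and the actions of all mapping classes, are piecewise linear.
\end{enumerate}
\end{thm}

In particular every invariant solution of the tropical relation is a rescaled limit of Hitchin representations. The points of Parreau's boundary are exactly the projectivized periods of nonzero higher laminations.

\subsection*{Laminations with the same length spectrum}
For $d=2$ the two balls coincide. In higher rank they do not.

\begin{prop}\label{p.counter}
For every $d\ge3$ there are distinct higher laminations with the same periods.
\end{prop}

Parreau's compactification is therefore a proper quotient of the ball of Theorem \ref{t.lam}. What makes the quotient a ball again is the following result.

\begin{thm}\label{t.fibre}
For every $p\in\calL_d$, the set of higher laminations with the same periods as $p$ is compact and contractible.
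\end{thm}

\subsection*{Comparison to earlier work}
For surfaces with punctures, Fock and Goncharov have global positive coordinates on their moduli spaces, and hence a tropical compactification by a sphere \cite{FG,FG2}. Le interpreted its points using buildings \cite{Le}. For closed surfaces they proposed to define laminations as equivariant tropical configurations of flags on a cyclic set \cite{FG}; see also \cite{Le}. Our definition is a version of theirs, written with three-term relations as in \cite{SW} and restricted to aperiodic points. For $d=2$ it is Bonahon's description by geodesic currents \cite{Bon}. Coordinates for $\mathrm{SL}_3$-webs on closed surfaces were recently given by Sun and Wang \cite{SunW}.

The boundary of $\Hit_d$ has been studied through geodesic currents in \cite{MZ,BIPP1,Reid}, and for $d=3$ through Blaschke metrics in \cite{OT}. For products of copies of $\PSL(2,\R)$, the length boundary was shown to be a sphere in \cite{BIPP2}, and a closed ball compactification was found in \cite{MOT}.

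Our starting point is the proof of the collar lemma by Beyrer and Pozzetti \cite{BP}, which extends that of Lee and Zhang \cite{LZ}. It compares projective cross ratios on pencils, which see simple roots, with Grassmannian cross ratios, which see fundamental weights. We use this comparison uniformly along degenerations. Groups other than $\PSL(d,\R)$ are not treated here.

\subsection*{Sketch of the proof}
We cut $\Sigma$ along a simple closed curve $c$. The coordinates of Bonahon and Dreyer \cite{BD} break down when a root length of $c$ tends to zero. We replace the length and twist parameters of $c$ by $2(d-1)$ Hankel determinants, which take arbitrary positive values. These are the cluster coordinates of the Coxeter--Toda lattice \cite{GSV}; their use for cutting along a curve appears, for quantum cluster varieties, in \cite{SS}. The resulting coordinates extend continuously to $\calL_d$ and determine a lamination. This gives Theorem \ref{t.lam}.

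For Theorem \ref{t.fibre} we encode a lamination by its Grassmannian cross ratios, which the periods determine, and by $d-1$ densities on the circle. The lamination is recovered from these by max-plus iterated integrals, much as in \cite{BBO}. The data satisfy a tropical form of the zero curvature equation of Toda field theory \cite{LS}. The main step is to prove that, when the Grassmannian cross ratios are fixed, this nonlinear equation survives linear interpolation of the densities. Finally, Edwards' cell-like approximation theorem shrinks the fibres.

\subsection*{Outline of the paper}
Section \ref{s.prel} fixes notation, and Section \ref{s.cr} contains the estimates on cross ratios. Theorem \ref{t.lam} is proved in Section \ref{s.coord}. Section \ref{s.dens} introduces the densities. Theorems \ref{t.fibre} and \ref{t.ball} are proved in Section \ref{s.ball}, and Proposition \ref{p.counter} in Section \ref{s.counter}.

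\section{Preliminaries}\label{s.prel}

\begin{notation}
We keep the following conventions.
\begin{itemize}
\item The circle $\dg$ is oriented, and $[x,y]$ is the positive arc from $x$ to $y$. A tuple is \emph{cyclically ordered} if it is positively ordered for one of the two orientations.
\item A \emph{box} is a product of two disjoint closed arcs. We speak of $\Lambda$-arcs and $\Lambda$-boxes when all endpoints are in $\Lambda$.
\item $\g_+$ and $\g_-$ are the attracting and repelling fixed points of $\g\ne1$.
\item $M(x)$ is the multiplicity of $x$ in the multiset $M$, and $[k]=\{1,\dots,k\}$.
\item For $a=(a_1,\dots,a_{d-1})$ we set $a_0=a_d=0$ and $\alpha_ia=2a_i-a_{i-1}-a_{i+1}$.
\item $\Pp$ denotes the quotient of the nonzero vectors by positive scalars.
\end{itemize}
\end{notation}

To handle one-sided limits we use the \emph{doubled circle} $\D$. It is obtained by replacing each $x\in\dg$ by two consecutive points $x-0$ and $x+0$. The interval $[x-0,x+0]$ is called a \emph{gap}. With the order topology, $\D$ is compact and has a basis of closed and open intervals. Convergence to $x-0$, resp. $x+0$, is convergence to $x$ from the left, resp. right. We write $\D^{(m)}$ for the set of $m$-tuples with distinct images in $\dg$. Boxes in $\D^{(2)}$ may have sides that are gaps or single points.

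\subsection{Hitchin representations}
We use the following results of Labourie \cite{Lab} and Fock--Goncharov \cite{FG}. Let $\rho\in\Hit_d$. For $\g\neq1$, the element $\rho(\g)$ has a lift to $\mathrm{SL}(d,\R)$ with distinct positive eigenvalues. There is an equivariant flag curve $\xi$, depending continuously on $\rho$, such that $\xi(\g_+)$ is the attracting flag of $\rho(\g)$. It is \emph{Frenet}: for multisets $M$ of size at most $d$, the sum $\xi(M)=\sum_x\xi^{M(x)}(x)$ is direct and continuous in $M$. It is also \emph{positive}, in a sense recalled in Section \ref{s.dens}.

The Weyl chamber length compactification \cite{Par} is the closure of the image of $\rho\mapsto(\rho,[\omega])$ in the product of the one-point compactification of $\Hit_d$ with $\Pp(\R^{[d-1]\times\G})$.

\section{Cross ratios}\label{s.cr}

\subsection{Projective cross ratios}
For $t>0$ put $a\oplus_tb=t\log(e^{a/t}+e^{b/t})$, and put $a\oplus_0b=\max(a,b)$.

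\begin{defn}
A \emph{$t$-Pl\"ucker function} on a cyclically ordered set $Y$ is a real function $p$ on multisets of size $d$ in $Y$ such that
\begin{equation}\label{e.pl}
p(Sxz)+p(Syw)=\big(p(Sxy)+p(Szw)\big)\oplus_t\big(p(Sxw)+p(Syz)\big)
\end{equation}
for all $S$ and all cyclically ordered $(x,y,z,w)$.
\end{defn}

The relation is equivalent to $(-[x,y|z,w]_S)\oplus_t(-[y,z|w,x]_S)=0$. So these two cross ratios are nonnegative, and they determine $t$.

The function $p_\rho$ is $1$-Pl\"ucker. Indeed, by the Frenet property, $x\mapsto\xi(Sx)$ is a continuous injection of $\dg$ into the pencil of hyperplanes containing $\xi(S)$. It therefore preserves cyclic order, and \eqref{e.pl} is the Pl\"ucker relation in $\R^d/\xi(S)$.

A function is \emph{trivial} if it has the form $M\mapsto\sum_xf_{M(x)}(x)$ with $f_0=0$. Constants are trivial. If $Y$ is infinite, a trivial function determines $f$. The \emph{class} of $p$ is its class modulo trivial functions. A finite formal linear combination $F$ of multisets is \emph{balanced} if all trivial functions vanish on it. Then $p(F)$ depends only on the class of $p$.

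\begin{lem}\label{l.span}
If $|Y|\ge4$, a function with vanishing cross ratios is trivial. Equivalently, the cross ratios span the balanced combinations.
\end{lem}

\begin{proof}
For $x\neq y$, the difference $p(Tx)-p(Ty)$ does not change when an element of $T$ moves between two points other than $x,y$. So it is a function $\phi_{xy}(T(x),T(y))$. Using a third point $z\notin T$ we get
$$\phi_{xy}(i,j)=\phi_{xz}(i,0)-\phi_{yz}(j,0).$$
By the case $i=j=0$, after subtracting a function $\sum_xM(x)f(x)$ we may assume $\phi_{xy}(0,0)=0$. The case $j=0$ then shows that $g_x(i)=\phi_{xz}(i,0)$ is independent of $z$. Hence $p(M)-\sum_x\sum_{i<M(x)}g_x(i)$ is constant.
\end{proof}

\begin{lem}\label{l.exch}
Let $Y$ be the disjoint union of consecutive arcs $A,C,A',C'$. Let $m:Y\to[d]$ have sum at least $d-1$ on each of $C$ and $C'$. If two $t$-Pl\"ucker functions agree on all multisets $M\le m$ which miss $A$ or miss $A'$, then they agree on all $M\le m$.
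\end{lem}

\begin{proof}
Let $M=Sxz$ with $x\in A$ and $z\in A'$. As $|S|=d-2$, there are $y\in C$ and $w\in C'$ with $Syw\le m$. The other five multisets in \eqref{e.pl} are bounded by $m$ and have fewer elements in $A\cup A'$. We conclude by induction.
\end{proof}

Consider a triangulated polygon with vertices in $Y$. For a positively ordered triangle $(x,y,z)$ write $p_{i,j,k}=p(x^iy^jz^k)$. The \emph{triple ratios}, for $i,j,k\ge1$ with sum $d$, are
$$T_{ijk}(x,y,z)=p_{i-1,j,k+1}-p_{i+1,j,k-1}+p_{i,j+1,k-1}-p_{i,j-1,k+1}+p_{i+1,j-1,k}-p_{i-1,j+1,k}.$$
If the edge $xy$ is the diagonal of the positively ordered quadrilateral $(x,z,y,w)$, its \emph{double ratios} are
$$D_i(x,y)=[x,y|z,w]_{x^{i-1}y^{d-i-1}},\qquad 1\le i\le d-1.$$
Up to sign conventions these are the coordinates of \cite{FG,BD}. They are balanced, $T_{ijk}(x,y,z)=T_{jki}(y,z,x)$, and $D_i(x,y)=D_{d-i}(y,x)$.

\begin{lem}\label{l.poly}
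The class of a $t$-Pl\"ucker function on the vertices of a triangulated polygon is determined by $t$ and its triple and double ratios.
\end{lem}

\begin{proof}
Let $h$ be the difference of two such functions with the same data. On a triangle $(x,y,z)$, suppose that $h_{i,j,0}=0$ and that $h_{i,j,1}$ is constant. The equations $T_{ijk}=0$ then show, by induction on $k$, that $h_{i,j,k}$ depends only on $k$. So a trivial function supported at $z$ makes $h$ vanish on the triangle.

On a first triangle the supposition can be arranged by subtracting a function $f(i)+f'(j)$, because the pairs $(i,j)$ with $i+j\in\{d-1,d\}$ are the edges of a path. On each further triangle it follows from $D_i=0$. So we may assume that $h$ vanishes on all triangles. Now apply Lemma \ref{l.exch} along the diagonals, with $m=d$ and with $C,C'$ single points.
\end{proof}

\subsection{Grassmannian cross ratios}
Put $B_k(x,y)=p(x^ky^{d-k})$. For a box $R=[x,x']\times[y,y']$ and $1\le k\le d-1$ define
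$$\mu_k(R)=B_k(x,y)+B_k(x',y')-B_k(x,y')-B_k(x',y),\qquad \mu=\textstyle\sum_k\mu_k.$$
For $p_\rho$ these are the logarithms of the Grassmannian cross ratios of \cite{BP}. They are additive under subdivision of boxes. We call $\mu(R)$ the \emph{mass} of $R$.

For multisets of equal size in an arc, write $A\le A'$ if $A'$ is obtained from $A$ by moving points in the positive direction.

\begin{lem}\label{l.osc}
Let $p$ be $t$-Pl\"ucker, let $I\times J$ be a box, and let $A\le A'$ be multisets of size $k$ in $I$. As $M$ ranges over the multisets of size $d-k$ in $J$, the function $p(A'M)-p(AM)$ is nondecreasing, and its oscillation is at most $\mu_k(I\times J)$. In particular $\mu_k\ge0$.
\end{lem}

\begin{proof}
The expression $p(AM)+p(A'M')-p(AM')-p(A'M)$ is additive in the pair $(A,A')$ and in the pair $(M,M')$. Moving one point at a time writes it as a sum of nonnegative cross ratios when $A\le A'$ and $M\le M'$. It is therefore largest when the four multisets are concentrated at the endpoints, where it equals $\mu_k(I\times J)$.
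\end{proof}

Let $F$ be balanced, and let $F'$ be obtained by replacing one point $x\in I$ of its support by $x'\in I$, all other points being in $J$. For each $k\geq 1$, the coefficients of the multisets with $M(x)=k$ add up to zero. Hence
\begin{equation}\label{e.move}
|p(F)-p(F')|\le C_F\,\mu(I\times J),
\end{equation}
where $C_F$ depends only on the coefficients of $F$.

\subsection{Invariant cross ratios}
Let $\calX$ be the set of pairs $(t,p)$, where $t\ge0$ and $p$ is a $\G$-invariant class of $t$-Pl\"ucker functions on $\Lambda$. We give it the topology of convergence of $t$ and of each $p(F)$. It is a closed cone in a product of lines. Its slice $\calX_0$ at $t=0$ is $\calL_d$, and $p_\rho\in\calX_1$.

Fix finitely many $\Lambda$-boxes $R_j$ such that the translates of their interiors cover all pairs of distinct points. Put $\|p\|=t+\sum_j\mu(R_j)$.

\begin{lem}\label{l.cpt}
For every $\Lambda$-box $R$ and every balanced $F$, the functions $\mu(R)$ and $|p(F)|$ on $\calX$ are bounded by multiples of $\|p\|$. So $\|\cdot\|$ vanishes only at the origin, and $\{\|p\|=1\}$ is compact.
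\end{lem}

\begin{proof}
The box $R$ can be subdivided into $\Lambda$-boxes contained in translates of the $R_j$. If $(x,y,z,w)$ is positively ordered, Lemma \ref{l.osc} bounds $[x,y|z,w]_S$ by the mass of a box $[x,y]\times J$. Every other cross ratio is, up to sign, one of these or a difference of two. Now apply Lemma \ref{l.span} and Tychonoff's theorem.
\end{proof}

Call a representative $p$ \emph{regular} if $p(x^d)=0$ and each function $p(x_1^{k_1}\cdots x_m^{k_m})$ extends continuously to $\D^{(m)}$, with the same value at $x-0$, $x$ and $x+0$ whenever $x\in\Lambda$.

\begin{prop}\label{p.reg}
Every element of $\calX$ has a regular representative. A box $[x-0,x+0]\times J$ has zero mass, unless $x=\g_+$ and $J$ contains the gap at $\g_-$ for some $\g\ne1$.
\end{prop}

\begin{proof}
For a $\Lambda$-arc $J$ and $x\notin J$, let $m(x,J)$ be the infimum of $\mu(I\times J)$ over $\Lambda$-arcs $I$ containing $x$ in their interior.

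Let $x\in\Lambda$. As $x$ is a conical limit point, there are distinct $\g_n\in\G$ and a $\Lambda$-box $I_0\times J_0$ whose interior contains all the sets $\{\g_nx\}\times\g_nJ$. The points $\g_nx$ are distinct, so $\sum_nm(\g_nx,\g_nJ)\le\mu(I_0\times J_0)$. By invariance $m(x,J)=0$. If $x=\g_+$ and $\g_-\notin J$, the same argument applies to infinitely many disjoint arcs $\g^{-n}J$.

For every $w\in\D$, the mass of $[u,u']\times J$ tends to $0$ as $u,u'\to w$, since bounded monotone functions have one-sided limits. Cut the circle into two arcs at points outside $\Lambda$. For each arc choose a point of $\Lambda$ outside its closure, and call it $o(x)$ for $x$ in that arc. Given any representative $p_0$, put
$$p(M)=p_0(M)-\sum_{x\in\operatorname{supp}M}p_0\big(x^{M(x)}o(x)^{d-M(x)}\big).$$
By Lemma \ref{l.osc}, moving one point of the support within an arc $I$ on which $o$ is constant changes $p(M)$ by at most $\mu(I\times J)$, where $J$ contains $o$ and the other points. So $p$ is regular. The statement on masses follows from the second paragraph by continuity.
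\end{proof}

From now on elements of $\calX$ are represented by regular functions. Relation \eqref{e.pl}, Lemma \ref{l.osc} and estimate \eqref{e.move} extend to $\D$ by continuity.

The values at periodic points are one-sided limits, so their continuity on $\calX$ needs an argument.

\begin{prop}\label{p.cont}
Let $F$ be balanced. Suppose that each point of its support either lies in $\Lambda$, or has the form $\g_+-0$ with all other points of the support in the open arc $(\g_-,\g_+)$. Then $p\mapsto p(F)$ is continuous on $\calX$.
\end{prop}

\begin{proof}
Consider such a point $z=\g_+-0$. Replacing $\g$ by a power, choose an orbit $u_n=\g^nu_0$ in $\Lambda\cap(\g_-,\g_+)$ such that the other points are interior to $J=[u_{-1},u_0]$. For $0\le j<n$, the boxes $\g^{-j}([u_n,z]\times J)$ do not overlap and lie in $[u_1,z]\times[\g_-+0,u_0]$. By Lemma \ref{l.cpt}, there is a constant $C$ independent of $n$ and $p$ with
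$$\mu([u_n,z]\times J)\le C\|p\|/n.$$
Replace each such point $z$ by its $u_n$. By \eqref{e.move}, this exhibits $p(F)$ as a locally uniform limit of continuous functions.
\end{proof}

\subsection{Periods}
By invariance there are unique numbers $\sigma_k(\g,x)$ with
$$p(M)-p(\g M)=\sum_{x\in\operatorname{supp}M}\sigma_{M(x)}(\g,x).$$
They form a cocycle. The number $\sigma_1(\g,x)$ is a linear combination of the differences $p(M)-p(\g M)$, where $M$ runs over the $d$-subsets of any $(d+1)$-set containing $x$. For a set $A$ of $d-k$ other points,
\begin{equation}\label{e.sigma}
\sigma_k(\g,x)=p(x^kA)-p(\g(x^kA))-\sum_{a\in A}\sigma_1(\g,a).
\end{equation}
So $\sigma_k(\g,\cdot)$ is continuous on $\D$. We define the \emph{periods} by
$$\omega_k(\g)=\sigma_k(\g,\g_+-0).$$
For $p_\rho$ they are the lengths of the introduction. Since
\begin{equation}\label{e.B}
B_k(x,y)-B_k(\g x,\g y)=\sigma_k(\g,x)+\sigma_{d-k}(\g,y),
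\end{equation}
we have $\sigma_k(\g,\g_+\pm0)=\omega_k(\g)=-\sigma_{d-k}(\g,\g_-\pm0)$.

\begin{lem}\label{l.per}
The periods are continuous on $\calX$. Moreover, for $p,p'\in\calX$:
\begin{enumerate}
\item If the class $p-p'$ has a bounded representative, then $p$ and $p'$ have the same periods.
\item If $p$ and $p'$ have the same periods, they have regular representatives with $B=B'$ and $\sigma=\sigma'$. In particular $\mu_k=\mu_k'$.
\end{enumerate}
\end{lem}

\begin{proof}
Formula \eqref{e.sigma}, with auxiliary points in $\Lambda\cap(\g_-,\g_+)$, writes $\omega_k(\g)$ as $p(F)$ with $F$ as in Proposition \ref{p.cont}. This gives continuity. The sum of the absolute values of the coefficients of $F$ is bounded in terms of $d$, and $\omega_k(\g^n)=n\omega_k(\g)$. This gives (1).

For (2) we use an argument going back to Otal \cite{Ot}. Let $x,y,x',y'\in\Lambda$ be distinct. Choose $\g_n\to x$ locally uniformly off $y$, and $\eta_n\to x'$ locally uniformly off $y'$. Drop the index $n$ and the symbol $-0$. By the cocycle identity, $\omega_k(\g\eta)-\omega_k(\g)-\omega_k(\eta)$ equals
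$$\big(\sigma_k(\g,(\eta\g)_+)-\sigma_k(\g,\g_+)\big)+\big(\sigma_k(\eta,(\g\eta)_+)-\sigma_k(\eta,\eta_+)\big).$$
Compute the two brackets from \eqref{e.B}, with second point $\g^{-1}u$ and $\eta^{-1}u$ respectively, where $u$ is a fifth point. Since $\g_+,(\g\eta)_+\to x$ and $\eta_+,(\eta\g)_+\to x'$, the sum converges to
$$B_k(x',y)-B_k(x,y)+B_k(x,y')-B_k(x',y').$$
So this expression is the same for $p$ and $p'$. It follows that $B_k-B_k'$ has the form $f_k(x)+\tilde f_k(y)$. As $B_k(x,y)=B_{d-k}(y,x)$, we can take $\tilde f_k=f_{d-k}$. Adding the corresponding trivial function to $p'$ preserves regularity and gives $B=B'$. By \eqref{e.B}, $\sigma_k-\sigma_k'$ is then independent of $x$, and it vanishes at $\g_+-0$.
\end{proof}

By (2) and Lemma \ref{l.cpt}, only the zero lamination has all periods zero.

\section{Coordinates for higher laminations}\label{s.coord}

\subsection{The coordinates}
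Fix a hyperbolic metric and an element $c\in\G$ representing a non-separating simple closed geodesic. Its lifts cut the universal cover into \emph{pieces}. Each boundary geodesic of a piece $P$ is the axis of a unique conjugate $\g$ of $c^{\pm1}$ such that $P$ lies on the side of the arc $(\g_-,\g_+)$. We call $\g_+-0$ a \emph{vertex} of $P$, of type $\pm$. Let $Z_P$ be the set of vertices of $P$, and $\Lambda_P$ the set of points of $\Lambda$ at which $Z_P$ accumulates.

An ideal triangulation of the twice punctured surface $\Sigma\setminus c$ has $2|\chi|$ triangles and $3|\chi|$ edges, where $\chi=\chi(\Sigma)$. It lifts to a triangulation with vertex set $Z_P$. The triple and double ratios of $p\in\calX$ form a vector $v(p)\in\R^N$.

Let $x=\g_+-0$ be a vertex of type $\pm$. List its neighbours $u_m$ in positive order, with $u_{m+r}=\g u_m$. Define linear forms on $\R^N$ by
$$L_i^\pm=\sum_{m=0}^{r-1}\Big(D_i(x,u_m)+\sum_{j+k=d-i}T_{ijk}(x,u_m,u_{m+1})\Big).$$

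\begin{lem}\label{l.L}
We have $L_i^\pm(v(p))=\alpha_i\omega(c^{\pm1})$. The map $L=(L^+,L^-):\R^N\to\R^{2d-2}$ is onto.
\end{lem}

\begin{proof}
The first claim is the computation of \cite{BD}. With $n=d-i$, put
$$F(u,u')=p(x^iu^n)+p(x^iu^{n-1}u')-p(x^{i+1}u^{n-1})-p(x^{i-1}u^nu').$$
Then $D_i(x,u_m)=F(u_m,u_{m-1})-F(u_m,u_{m+1})$, and the inner sum telescopes to $F(u_m,u_{m+1})-F(u_{m+1},u_m)$. The total is $F(u_0,u_{-1})-F(\g u_0,\g u_{-1})=\alpha_i\sigma(\g,x)$.

Suppose $\sum\phi^\pm(i)L_i^\pm=0$. Put $\phi^\pm(0)=0$, and write $\phi_x=\phi^\pm$ according to the type of $x$. On any triangle, $\phi_x(i)+\phi_y(j)+\phi_z(k)=0$ whenever $i+j+k=d$ and $0\le i,j,k<d$. Comparing $k=0$ with $k=1$ gives $\phi_x(i)=\phi_y(i)=i\phi_z(1)$, and then $d\phi_z(1)=0$. Hence $\phi^\pm=0$.
\end{proof}

Fix a rational linear map $\pi:\R^N\to\R^{N-2d+2}$ such that $(L,\pi)$ is invertible.

Let $P,P'$ be the pieces having $c_+-0$ and $c_--0$, respectively, as a vertex. Choose other vertices $x_0\in Z_P$ and $y_0\in Z_{P'}$. Let $O=\{x_m=c^mx_0\}$ and $O'=\{y_m=c^my_0\}$. Since $c$ acts freely on $O\cup O'$, the restriction of $p$ to $d$-subsets of $O\cup O'$ has a $c$-invariant representative $\hat p$. Put
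$$q_k(m)=\hat p(x_m\cdots x_{m+k-1}\,y_0\cdots y_{d-k-1}),\qquad 0\le k\le d.$$
We may still add a constant for each point of $O$, and another for each point of $O'$. We fix these by requiring $q_0=q_d=0$.

Each $q_k(m)$ is the value of $p$ on a fixed rational balanced combination. Indeed, any $d$-subset can be balanced by adding a combination of differences $M-cM$ and of the two sets defining $q_0$ and $q_d$, and $\hat p$ vanishes on these. Define
$$\Phi(p)=\big((q_k(0),q_k(1))_{1\le k\le d-1},\ \pi(v(p))\big)\in\R^N.$$
By Proposition \ref{p.cont}, $\Phi$ is continuous on $\calX$. It is homogeneous of degree one.

\subsection{Injectivity}
\begin{lem}\label{l.toda}
The numbers $t$, $q_k(0)$ and $q_k(1)$ determine $\hat p$ on all $d$-subsets of $O\cup O'$. They also determine $L(v(p))$.
\end{lem}

\begin{proof}
Apply \eqref{e.pl} to $(x_m,x_{m+k},y_{d-k},y_0)$ and $S=x_{m+1}\cdots x_{m+k-1}\,y_1\cdots y_{d-k-1}$:
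$$q_k(m-1)+q_k(m+1)=2q_k(m)\oplus_t\big(q_{k+1}(m-1)+q_{k-1}(m+1)\big).$$
This determines $q_k(m+1)$ from the two preceding times by increasing induction on $k$, and $q_k(m-1)$ from the two following times by decreasing induction. So $\hat p(AA')$ is known when $A\subset O$ and $A'\subset O'$ are intervals.

Let $A'$ be an interval and $A$ not. Let $x,x''$ be the extreme points of $A$, let $x'\in O\setminus A$ lie between them, and let $y\in O'\setminus A'$ be such that $A'y$ is an interval. Relation \eqref{e.pl} for $(x,x',x'',y)$ expresses $\hat p(AA')$ through sets whose part in $O$ has smaller diameter and whose part in $O'$ is an interval. So $\hat p(AA')$ is known for all $A$. The same induction on the diameter of $A'$ gives the first claim.

Let $A\subset O$ have $k$ elements and put $z=c_+-0$. By Lemma \ref{l.osc}, $p((c^nA)M)-p((c^nA)M')$ tends to $p(z^kM)-p(z^kM')$. So by \eqref{e.sigma}, $\omega_k(c)$ is a limit of values on balanced combinations of $d$-subsets of $O$. The same holds for $\omega_k(c^{-1})$ and $O'$. Now use Lemma \ref{l.L}.
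\end{proof}

\begin{lem}\label{l.glue}
Let $Y\subset(\g_-,\g_+)$ and $Y'\subset(\g_+,\g_-)$ contain $\g$-orbits $Q$ and $Q'$. Let $p,p'$ be $t$-Pl\"ucker functions on $Y\cup Y'$. If $p-p'$ is trivial on $Y$, on $Y'$, and on the $d$-subsets of $Q\cup Q'$, then it is trivial.
\end{lem}

\begin{proof}
We may assume that $p=p'$ on $Y$ and on $Y'$. On $d$-subsets of $Q\cup Q'$ we have $p-p'=\sum f_1(x)$, and restricting to $Q$ and to $Q'$ gives $f_1=0$.

Let $I\subset(\g_-,\g_+)$ and $I'\subset(\g_+,\g_-)$ be compact arcs. Apply Lemma \ref{l.exch} with $A=Y\cap I$, $A'=Q'$, and $C,C'$ the two tails of $Q\setminus I$, taking $m=d$ on $A$ and $m=1$ elsewhere. Apply it again with $A=(Y\cap I)\cup Q$, $A'=Y'\cap I'$, and $C,C'$ the two tails of $Q'\setminus I'$, taking $m=d$ on $I\cup I'$ and $m=1$ elsewhere. We obtain $p=p'$ on all multisets in $I\cup I'$.
\end{proof}

\begin{prop}\label{p.inj}
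The map $\Phi$ is injective on each slice $\calX_t$.
\end{prop}

\begin{proof}
Let $\Phi(p)=\Phi(p')$. By Lemma \ref{l.toda}, $v(p)=v(p')$. By Lemma \ref{l.poly} and regularity, the two classes agree on $Z_P\cup\Lambda_P$ for every piece $P$. Lemma \ref{l.glue}, with the orbits $O$ and $O'$, shows that they agree on $\Lambda_P\cup\Lambda_{P'}$. By invariance this holds for any two adjacent pieces.

The pieces are the vertices of a tree. Add one piece at a time, and use Lemma \ref{l.glue} with orbits in the sets $\Lambda_P$ of the two pieces being joined. We find that the classes agree on $\bigcup_P\Lambda_P$. This set is dense, so they agree on $\Lambda$ by regularity.
\end{proof}

\subsection{Surjectivity}
We use the theorem of Bonahon and Dreyer \cite{BD}, applied to the maximal lamination obtained by spinning our triangulation around $c$. It says that a vector $v$ is of the form $v(p_\rho)$ if and only if $L_i^+(v)=L_{d-i}^-(v)>0$ for all $i$. It also says that $\rho$ is determined by $v(p_\rho)$ and $d-1$ further double ratios, and hence by the class of $p_\rho$.

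\begin{prop}\label{p.surj}
The map $\rho\mapsto\Phi(p_\rho)$ is a homeomorphism from $\Hit_d$ to $\R^N$.
\end{prop}

\begin{proof}
It is continuous and injective. By invariance of domain it suffices to show that it is onto.

Write $\rho(c)=\operatorname{diag}(\lambda_1,\dots,\lambda_d)$, and let $a,b\in\R^d$ span $\xi^1(x_0)$ and $\xi^1(y_0)$. The points $x_0,y_0$ separate $c_+$ from $c_-$. Projecting from $\xi(c_+^{i-1}c_-^{d-i-1})$ shows that $a_{i+1}/a_i$ and $b_{i+1}/b_i$ have opposite signs. So all terms in the Laplace expansion of the determinant defining $q_k(m)$ have the same sign. Let $\Delta_A=\prod|\lambda_i-\lambda_j|$, the product being over $i<j$ in $A$. After scaling $a$ and $b$ so that $q_0=q_d=0$,
$$e^{q_k(m)}=\sum_{|A|=k}\Delta_A\Delta_{[d]\setminus A}\prod_{i\in A}|a_i|\lambda_i^m\prod_{i\notin A}|b_i|=\sum_{|A|=k}\Delta_A^2\prod_{i\in A}r_i\lambda_i^m,$$
where $r_i=|a_i/b_i|\prod_{j\ne i}|\lambda_i-\lambda_j|^{-1}$. By the Cauchy--Binet formula,
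\begin{equation}\label{e.hankel}
e^{q_k(m)}=\det(s_{m+i+j})_{0\le i,j<k},\qquad s_n=\textstyle\sum_ir_i\lambda_i^n.
\end{equation}

Now prescribe $q_k(0)$ and $q_k(1)$ arbitrarily for $k<d$, and put $q_d=0$. The determinant equations in \eqref{e.hankel} can be solved successively for $s_0,\dots,s_{2d-1}$. The $d\times d$ matrices $(s_{i+j})$ and $(s_{i+j+1})$ are then positive definite. By the solution of the truncated Stieltjes moment problem \cite{Akh}, we have $s_n=\sum r_i\lambda_i^n$ for $n<2d$, with $r_i>0$ and $\lambda_1>\dots>\lambda_d>0$. Moreover $\prod\lambda_i=e^{q_d(1)-q_d(0)}=1$.

By \cite{BD} there is $\rho$ such that $\rho(c)$ has these eigenvalues and $\pi(v(p_\rho))$ has any prescribed value. Bend $\rho$ along $c$ by a positive diagonal matrix. This keeps $\rho$ in $\Hit_d$, preserves $v(p_\rho)$ and $a$, and multiplies $b$ by that matrix. So we can attain $(r_i)$ up to scale, and the scale is fixed by $q_d=0$.
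\end{proof}

\begin{proof}[Proof of Theorem \ref{t.lam}]
The map $(t,\Phi):\calX\to[0,\infty)\times\R^N$ is continuous, homogeneous and injective. By Lemma \ref{l.cpt} it is proper. Its image is therefore closed, and it contains $(0,\infty)\times\R^N$ by Proposition \ref{p.surj}. So it is a homeomorphism, and $\calX_1=\Hit_d$. Thus $\Pp\calX$ is a closed hemisphere with interior $\Hit_d$ and boundary $\Pp\calL_d$. The cross ratios embed it in projective space, as they determine $t$ and the class of $p$. Statement (1) is the continuity of the periods.

Let $h:\calX\to\R$ be a period, or a component of $\Phi$ composed with a mapping class. It is continuous and homogeneous. On $\Hit_d$, the functions $e^h$ and $e^{\Phi}$ are built from eigenflags of finitely many elements $\rho(\g)$, so they are semi-algebraic. The graph of $h$ on $\calL_d=\R^N$ is the set of limits of sequences $t_n(\Phi,h)(p_{\rho_n})$ with $t_n\to0$. It is thus the logarithmic limit set of a semi-algebraic subset of $\R_{>0}^{N+1}$. Such a set is a finite union of polyhedral cones \cite{Ale}. This proves (2).
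\end{proof}

\section{Transfer matrices and densities}\label{s.dens}

In this section we fix a regular representative $p$ of a higher lamination.

\subsection{Transfer matrices}
We use matrices indexed by subsets of $[d]$, with entries in $[-\infty,\infty)$. They are multiplied in the max-plus sense and compared entrywise. Given $t_n\to0$, the \emph{tropical limit} of a sequence of totally nonnegative $d\times d$ matrices is the array of limits of $t_n\log(\text{minor})$. By the Cauchy--Binet formula, tropical limits respect products.

An \emph{$i$-move} replaces $i$ by $i+1$ in a subset containing $i$ but not $i+1$. Let $Y_i(a)$ be the tropical limit of $1+e^{a/t_n}E_{i+1,i}$. Its entry $(A',A)$ is $0$ if $A'=A$, is $a$ if an $i$-move turns $A$ into $A'$, and is $-\infty$ otherwise.

For $a=(a_1,\dots,a_{d-1})$, let $Y(a)$ be the supremum of all products of the matrices $Y_i(a_i)$. Its entry $(A',A)$ is $\sum n_ia_i$ if $A'$ is reached from $A$ by moves, $n_i$ of them being $i$-moves, and is $-\infty$ if $A'$ cannot be reached. The numbers $n_i\le d$ depend only on $A$ and $A'$. Let $X_i(a)$ and $X(a)$ be the transposes. A direct check gives
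\begin{equation}\label{e.comm}
X_i(a)Y_j(b)=Y_j(b)X_i(a)\qquad\text{if $i\ne j$ or $a+b\le0$.}
\end{equation}

Let $H(y,z)$ be the diagonal matrix with entry $\sum_{k\in A}(B_{k-1}-B_k)(y,z)$ at $A$. Then
$$H^{-1}X_i(a)H=X_i(a+\alpha_iB),\qquad H^{-1}Y_i(a)H=Y_i(a-\alpha_iB).$$
Let $W_k$ have entry $0$ at $([k]\cup A,A)$ for each $A$ disjoint from $[k]$, and $-\infty$ elsewhere. It is the tropical form of exterior multiplication by $e_1\wedge\dots\wedge e_k$.

For $(y,y',z)\in\D^{(3)}$ define
\begin{multline}\label{e.nu}
\nu_i(y,y';z)=\max_A\big(p(Ayy'z^{d-i-1})+p(Az^{d-i+1})\\-p(Ayz^{d-i})-p(Ay'z^{d-i})\big),
\end{multline}
where $A$ runs over the multisets of size $i-1$ in $\{y,y'\}$. This function is continuous, and symmetric in $y$ and $y'$.

\begin{prop}\label{p.transfer}
For positively ordered $(y,y',z',z)$ in $\Lambda$ there are tropical limits $U(y,y';z)$ and $V(z,z';y)$ of lower and upper unitriangular matrices with the following properties. Put $G(z,z';y)=H(y,z)^{-1}V(z,z';y)H(y,z')$.
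\begin{enumerate}
\item $U$ is multiplicative under concatenation of arcs, and $Y_i(\nu_i)\le U\le Y(\nu)$ with $\nu_i=\nu_i(y,y';z)$. The same holds for $V$, with $X_i$ and $\nu_{d-i}(z,z';y)$.
\item Let $(y_1,\dots,y_m,z)$ be positively ordered and $U_j=U(y_j,y_{j+1};z)$. Then
\begin{multline}\label{e.rec}
p(y_1^{k_1}\cdots y_m^{k_m}z^k)=\sum_jB_{k_j}(y_j,z)\\+\big(W_{k_1}U_1W_{k_2}\cdots U_{m-1}W_{k_m}\big)_{[d-k],\emptyset}.
\end{multline}
\item We have
\begin{equation}\label{e.flat}
U(y,y';z)\,G(z,z';y')=G(z,z';y)\,U(y,y';z').
\end{equation}
\item Let $\Theta\subset[d-1]$, and delete from the four matrices in \eqref{e.flat} the entries that require an $i$-move with $i\notin\Theta$. Then the entries of the two products differ by at most $\sum_{i\notin\Theta}\mu_i([y,y']\times[z',z])$.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem \ref{t.lam}, $p$ is a pointwise limit of functions $t_np_{\rho_n}$, for suitable choices of the $v_x^k$ with $|v_x^d|=1$. For each $\rho_n$, let $b(y,z)$ be a basis with
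$$b_k\in\xi^k(y)\cap\xi^{d-k+1}(z),\qquad b_k\wedge\dots\wedge b_d=\pm v_z^{d-k+1}.$$
Then $v_y^k=\pm e^{B_k(y,z)}b_1\wedge\dots\wedge b_k$, with $B$ computed for $p_{\rho_n}$. Write $b(y',z)=b(y,z)u$ and $b(y,z')=b(y,z)g$. The matrix $u$ is lower unitriangular, and $g$ is upper triangular. Positivity of $\xi$ \cite{FG,Lus} means that the signs of the $b_k$ can be chosen, continuously on any box, so that all minors of $u$ and $g$ not forced to vanish by triangularity are positive.

Let $U$ and $G$ be the tropical limits of $u$ and $g$; we will see that they exist. Multiplicativity and \eqref{e.flat} hold for $u$ and $g$. Expanding the exterior product in the successive bases $b(y_j,z)$ gives \eqref{e.rec}.

Neville elimination \cite{GP} writes $u$, in a fixed order, as a product of matrices $1+m_{ij}E_{i+1,i}$ with $1\le j\le i<d$. Here
$$m_{ij}=\frac{\delta_{a+1,j}\,\delta_{a,j-1}}{\delta_{a+1,j-1}\,\delta_{a,j}},\qquad a=i-j,$$
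and $\delta_{a,j}$ is the minor of $u$ with rows $a+1,\dots,a+j$ and columns $[j]$. We have $\log\delta_{a,j}=p_{\rho_n}(y^ay'^jz^{d-a-j})-B_a(y,z)-B_j(y',z)$. So the limits of the numbers $t_n\log m_{ij}$ are the terms of the maximum \eqref{e.nu}. This proves that $U$ exists and satisfies (1). Exchanging the roles of $y$ and $z$ reverses the basis and rescales it by $H$, which gives the claims on $V$ and $G$.

For (4), write \eqref{e.flat} as $ug'=gu'$ before the limit. Let $a<b$ be consecutive elements of $\{0,\dots,d\}\setminus\Theta$, and let a bar denote the diagonal block with indices in $(a,b]$. Take $A,A'\subset(a,b]$. The minor of $ug'=gu'$ with rows $[a]\cup A$ and columns $[a]\cup A'$ gives
$$g'_{[a],[a]}\,(\bar u\bar g')_{A,A'}\ \ge\ g_{[a],[a]}\,(\bar g\bar u')_{A,A'}.$$
Indeed, the left side is the whole Cauchy--Binet expansion for $ug'$, and the right side is part of the one for $gu'$. Also $g'_{[a],[a]}/g_{[a],[a]}=e^{\mu_a}$. Adjoining $(b,d]$ instead of $[a]$ gives the opposite inequality up to a factor $e^{\mu_b}$. Multiply over the blocks and pass to the limit.
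\end{proof}

\subsection{Densities}
By (1), $\nu_i(y,y';z)$ increases with the arc $[y,y']$. We record three more properties. By Lemma \ref{l.osc}, for a box $[y,y']\times J$,
\begin{equation}\label{e.base}
\operatorname*{osc}_{z\in J}\big(\nu_i(y,y';z)+\alpha_iB(y,z)\big)\le2\mu([y,y']\times J).
\end{equation}
By the definition of $\sigma$,
\begin{equation}\label{e.equiv}
\nu_i(\g y,\g y';\g z)=\nu_i(y,y';z)+\alpha_{d-i}\sigma(\g,z).
\end{equation}
Taking $A=y^{i-1}$, resp. $A=z^{d-i-1}$, in \eqref{e.nu} gives
\begin{equation}\label{e.touch}
\nu_i(y,x;z)+\nu_{d-i}(z,x;y)+\alpha_iB(y,z)\ge0.
\end{equation}

\begin{defn}
The \emph{densities} of $p$ are the functions $\kappa_i:\D\to[-\infty,\infty)$ given by
$$\kappa_i(w)=\alpha_iB(w,z)+\limsup_{y,y'\to w}\nu_i(y,y';z),\qquad y\ne y'\in\Lambda.$$
For $(w,w')\in\D^{(2)}$ we put $f_i(w,w')=\alpha_iB(w,w')-\kappa_i(w)-\kappa_{d-i}(w')$.
\end{defn}

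The densities are upper semicontinuous, and by \eqref{e.base} they do not depend on $z$. Part (2) of the next proposition takes the place of the collar lemma.

\begin{prop}\label{p.dens}
Let $\g\ne1$.
\begin{enumerate}
\item $f_i\ge0$. If $f_i(w,w')>0$, then $\mu_i$ vanishes on all boxes in a neighbourhood of $(w,w')$ in $\D^{(2)}$.
\item If $\mu_i$ is positive on the product of the gaps at $\g_+$ and $\g_-$, then $f_i$ vanishes at $(\g_+-0,\g_-+0)$ and at $(\g_++0,\g_--0)$.
\item Let $z\in\Lambda$, and let $w$ be the one of $\g_+\pm0$ lying on the same side of the axis of $\g$ as $z$. As $[y,y']$ shrinks to $\g_+$ from both sides, $\nu_i(y,y';z)$ tends to $\kappa_i(w)-\alpha_iB(w,z)$ for all $i$.
\end{enumerate}
\end{prop}

\begin{proof}
For a $\Lambda$-box $R=[y,y']\times[z',z]$ put
$$f_i(R)=-\nu_i(y,y';z')-\nu_{d-i}(z,z';y)-\alpha_iB(y,z').$$
The entry $([i],[i])$ of \eqref{e.flat} expresses $\mu_i(R)$ as a maximum over the subsets $A$ of size $i$. By Proposition \ref{p.transfer}(1), the term of $A$ is at most $-\sum_jn_jf_j(R)$, where $n_j$ counts the $j$-moves from $[i]$ to $A$. Equality holds if at most one move is needed. If $A\ne[i]$ then $n_i\ge1$. Hence
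\begin{equation}\label{e.compl}
f_i(R)\ge-\mu_i(R),\qquad\text{and}\qquad f_i(R)>d\,\mu(R)\ \Longrightarrow\ \mu_i(R)=0.
\end{equation}
As $R$ shrinks to a point $(w,w')$ of $\D^{(2)}$, its mass tends to $0$, and $\liminf f_i(R)=f_i(w,w')$ by \eqref{e.base}. This proves (1).

By symmetry it suffices to prove (2) and (3) for $w=\g_+-0$, $w'=\g_-+0$ and $z\in(\g_-,\g_+)$. Let $\hat\kappa_i$ be the limit of $\nu_i(y,y';z)+\alpha_iB(y,z)$ as $[y,y']$ shrinks to $\g_+$ from both sides. Clearly $\hat\kappa_i\ge\kappa_i(w)$. By \eqref{e.base} and Proposition \ref{p.reg}, we may compute $\hat\kappa_i$ with $w'$ in place of $z$. Put $\ell=\alpha_i\omega(\g)$, which is nonnegative by Theorem \ref{t.lam}(1). By \eqref{e.equiv},
$$\nu_i(\g^ny,\g^ny';w')=\nu_i(y,y';w')-n\ell.$$

If $\ell>0$, then $\hat\kappa_i=-\infty$, which gives (3). Also $f_i(R)\to\infty$ as $R$ shrinks to the product of the two gaps. So $\mu_i$ vanishes there by \eqref{e.compl}, and (2) is vacuous.

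If $\ell=0$, take $x\in\Lambda\cap(\g_-,\g_+)$. The numbers $\nu_i(w,\g^nx;w')$ and $\nu_{d-i}(w',\g^{-n}x;w)$ are independent of $n$. They are therefore equal to $\kappa_i(w)-\alpha_iB(w,w')$ and $\kappa_{d-i}(w')-\alpha_iB(w,w')$. So \eqref{e.touch} reads $f_i(w,w')\le0$, which gives (2). Finally apply \eqref{e.compl} to boxes shrinking to $[\g_+-0,\g_++0]\times\{w'\}$. We get
$$\hat\kappa_i\le\alpha_iB(w,w')-\kappa_{d-i}(w')=\kappa_i(w),$$
which gives (3).
\end{proof}

\subsection{Recovering the transfer matrices}
Keep $B$ fixed, and let $\kappa_i$ be any upper semicontinuous functions. For a box $R=I\times J=[y,y']\times[z',z]$ in $\D^{(2)}$, define
\begin{align*}
U^\kappa(I;z)&=\sup\ \prod_jY_{i_j}\big(\kappa_{i_j}(w_j)-\alpha_{i_j}B(w_j,z)\big),\\
V^\kappa(J;y)&=\sup\ \prod_jX_{i_j}\big(\kappa_{d-i_j}(w'_j)-\alpha_{i_j}B(y,w'_j)\big).
\end{align*}
The suprema run over all finite sequences of indices and all sequences $w_1\le w_2\le\cdots$ in $I$, resp. $w_1'\ge w_2'\ge\cdots$ in $J$. Put $G^\kappa(J;y)=H(y,z)^{-1}V^\kappa(J;y)H(y,z')$.

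Each entry involves at most $d^2$ moves. So these matrices are Lipschitz in the parameters, and by semicontinuity each supremum is attained by a single finite product. They are multiplicative under concatenation of intervals.

\begin{prop}\label{p.path}
Let $\kappa$ be the densities of $p$. For $y,y',z\in\Lambda$,
$$U(y,y';z)=U^\kappa([y+0,y'-0];z).$$
If $y,y'$ tend to the endpoints of an interval $I\subset\D$ that is not a point, and $z\to z_0$ with $I\times\{z_0\}\subset\D^{(2)}$, then $U(y,y';z)\to U^\kappa(I;z_0)$. The same holds for $V$.
\end{prop}

\begin{proof}
Write $\nu_i(w)=\kappa_i(w)-\alpha_iB(w,z)$ and fix $\epsilon>0$.

In every neighbourhood of a point $w\in\D$ there is a $\Lambda$-arc, not abutting $w$, on which $\nu_i\ge\nu_i(w)-\epsilon$. Choosing such arcs successively closer to $w$, we can make them disjoint, with the indices $i$ in any prescribed order. By Proposition \ref{p.transfer}(1), every neighbourhood of $w$ therefore contains a $\Lambda$-arc, not abutting $w$, on which $U\ge Y(\nu(w)-\epsilon)$. Apply this at the finitely many points of a product attaining $U^\kappa$. This gives $U\ge U^\kappa$ in the first claim, and $\liminf U\ge U^\kappa(I;z)$ in the second.

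Conversely, by compactness we can subdivide $[y,y']$ into $\Lambda$-arcs $I_j$, each containing a point $w_j\in\D$, such that
$$\nu_i(I_j;z)\le\max(\nu_i(w_j)+\epsilon,-1/\epsilon)\quad\text{for all }i.$$
Near a point of $\Lambda$ we use two one-sided arcs. Near a periodic point we use one two-sided arc and Proposition \ref{p.dens}(3). Then $U\le\prod_jY(\nu(I_j;z))$, and letting $\epsilon\to0$ gives $U\le U^\kappa$. Upper semicontinuity now gives $\limsup U\le U^\kappa(I;z)$ in the second claim. The point $z$ may vary because $B$ is continuous. The claims for $V$ follow by reversing the orientation.
\end{proof}

The \emph{defect} $\df^\kappa(R)$ is the largest absolute difference between corresponding entries of
$$U^\kappa(I;z)\,G^\kappa(J;y')\qquad\text{and}\qquad G^\kappa(J;y)\,U^\kappa(I;z'),$$
where two entries $-\infty$ have difference zero. It is subadditive under subdivision of $R$ by a grid. We write $\df_\Theta^\kappa$ for the defect obtained when only the $X_i$ and $Y_i$ with $i\in\Theta$ are allowed. Propositions \ref{p.transfer}(4) and \ref{p.path} give:

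\begin{cor}\label{c.flat}
Let $\kappa$ be the densities of $p$, and let $R$ be a box neither of whose sides is a point. If $\mu_i(R)=0$ for all $i\notin\Theta$, then $\df_\Theta^\kappa(R)=0$.
\end{cor}

\section{Proof of the ball theorem}\label{s.ball}

Let $p,p'\in\calL_d$ have the same periods. By Lemma \ref{l.per} we may assume $B=B'$ and $\sigma=\sigma'$. By \eqref{e.equiv}, $\nu_i-\nu_i'$ is a continuous invariant function on $\D^{(3)}$. Since $\G$ acts cocompactly on this space, the function is bounded. So $\kappa_i$ and $\kappa_i'$ are infinite at the same points, and elsewhere
\begin{equation}\label{e.bdd}
|\kappa_i-\kappa_i'|\le\sup|\nu_i-\nu_i'|<\infty.
\end{equation}
For $s\in[0,1]$ put $\kappa^s=(1-s)\kappa+s\kappa'$ and $f^s=(1-s)f+sf'$.

There are three steps. We show that $\kappa^s$ has no defect, then that it defines a higher lamination with the same periods, and finally that the fibres can be shrunk.

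\subsection*{Step 1: The interpolated densities have no defect}

\begin{lem}\label{l.small}
Let $\kappa$ be upper semicontinuous, with $\kappa_i(w)+\kappa_{d-i}(w')\le\alpha_iB(w,w')$ for all $i$ and all $(w,w')$ in a box $R$. Then $\df^\kappa(R)\le C\mu(R)$, where $C$ depends only on $d$.
\end{lem}

\begin{proof}
Put $\mathbf Y=U^\kappa(I;z)$ and $K=H(y,z)^{-1}H(y,z')$. Write $G^\kappa(J;y)=\mathbf XK$. The parameters of the factors $Y_i$ in $\mathbf Y$ and $X_i$ in $\mathbf X$ are
$$\kappa_i(w)-\alpha_iB(w,z)\qquad\text{and}\qquad\kappa_{d-i}(w')-\alpha_iB(y,w')+\alpha_iB(y,z).$$
Mixed differences of $B$ within $R$ are bounded by $\mu(R)$. So $G^\kappa(J;y')$ is within $O(\mu(R))$ of $\mathbf XK$, and $KU^\kappa(I;z')$ is within $O(\mu(R))$ of $\mathbf YK$. It remains to compare $\mathbf{YX}$ with $\mathbf{XY}$. The sum of the two displayed parameters is at most $2\mu(R)$. After the parameters of $\mathbf X$ are lowered by this amount, the two matrices commute by \eqref{e.comm}.
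\end{proof}

\begin{prop}\label{p.flat}
For every $s\in[0,1]$ and every box $R$, we have $\df^{\kappa^s}(R)=0$.
\end{prop}

\begin{proof}
Write $\df_\Theta$ for $\df_\Theta^{\kappa^s}$. We prove by induction on $\Theta$ that
$$\df_\Theta(R)=0\quad\text{whenever $\mu_i(R)=0$ for all $i\notin\Theta$.}$$
Lemma \ref{l.small} applies to $\kappa^s$, also when some of its values are replaced by $-\infty$. So boxes of zero mass have no defect. This settles $\Theta=\emptyset$. Now let $\Theta\ne\emptyset$, and let $Z$ be the closed set on which $f_i=f_i'=0$ for all $i\in\Theta$. Write $R=I\times J=[y,y']\times[z',z]$.

\smallskip
\emph{Case 1: $\mu_i(R)=0$ for some $i\in\Theta$.} Put $\Theta'=\Theta\setminus\{i\}$. Choose finite subsets of $I$ and $J$ containing all points used by products that attain the four matrices of $R$. Each of these matrices is then an alternating product of $\Theta$-matrices of the chosen points and $\Theta'$-matrices of the intervals between them. This defines a grid. A cell that is a product of two intervals has no defect, by induction. Every other cell has a side reduced to a point, so it has no defect by Lemma \ref{l.small}.

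\smallskip
\emph{Case 2: the corners $(y,z)$ and $(y',z')$ lie in $Z$.} For $i\in\Theta$ we have
$$\kappa_i^s(w)-\alpha_iB(w,z)=-f_i^s(w,z)-\kappa^s_{d-i}(z).$$
All these functions of $w$ attain their maximum at $y$. Similarly the parameters of $V^{\kappa^s}(J;y')$ all attain their maximum at $z'$. So, up to a diagonal factor independent of $s$, the first product in the definition of the defect is $Y(a)X(b)$, where
$$a_i=-\kappa^s_{d-i}(z),\qquad b_i=\alpha_iB(y',z)-\kappa_i^s(y')\qquad(i\in\Theta)$$
and the other parameters are $-\infty$.

An entry of $Y(a)X(b)$ is a maximum over intermediate subsets. Undoing an $i$-move on the intermediate subset increases the corresponding term by $a_i+b_i=f_i^s(y',z)\ge0$. So the maximum is attained at the subset on which no move in $\Theta$ can be undone. This subset does not depend on $s$, and hence the entry is an affine function of $s$.

In the same way the second product is, up to a diagonal factor, $X(b')Y(a')$ with $a_i'+b_i'=f_i^s(y,z')\ge0$. Its entries are also affine in $s$. The two products agree for $s=0$ and $s=1$ by Corollary \ref{c.flat}, and therefore for all $s$.

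\smallskip
\emph{Case 3: a side of $R$ is a gap.} By Proposition \ref{p.reg}, after removing boxes of zero mass we may assume that $R$ is the product of the gaps at some $\g_+$ and $\g_-$. If Case 1 does not apply, then Case 2 does, by Proposition \ref{p.dens}(2).

\smallskip
\emph{Case 4: $R$ misses $Z$.} By Proposition \ref{p.dens}(1), applied to $p$ or to $p'$, each point of $R$ has a neighbourhood on which some $\mu_i$ with $i\in\Theta$ vanishes. By compactness, $I$ and $J$ can be partitioned into closed and open intervals whose products lie in such neighbourhoods. Consecutive intervals are separated by gaps. So Cases 1 and 3 apply to all cells of the resulting grid.

\smallskip
\emph{Case 5: $R\cap Z$ lies in one side of $R$.} Cut off a strip along that side which is either a gap times an interval, or has arbitrarily small mass. Use Case 3 or Lemma \ref{l.small} on the strip, and Case 4 on the rest.

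\smallskip
\emph{The general case.} Suppose that a sub-box $R'=[u,u']\times[v',v]$ has its corners $(u,v')$ and $(u',v)$ in $Z$. Put $m_i=\mu_i(R')$. For $i\in\Theta$,
$$0\le f_i(u,v)+f_i(u',v')=-\alpha_im,$$
and the same holds for $f_i'$. Since $m_i\ge0$, and $m_i=0$ for $i\notin\Theta$, we get $\sum_im_i\,\alpha_im\le0$. The Cartan matrix is positive definite, so $m=0$. Thus $(u,v)$ and $(u',v')$ lie in $Z$.

It follows that the smallest box containing the compact set $R\cap Z$ satisfies the hypothesis of Case 2. Prolonging its sides divides the rest of $R$ into boxes which have zero mass or fall under Case 5.
\end{proof}

\subsection*{Step 2: Contracting the fibres}
For $z\in\Lambda$, define a function $p^z$ on multisets in $\Lambda$ by formula \eqref{e.rec}, with $U(y,y';z)$ replaced by $U^{\kappa^s}([y+0,y'-0];z)$. By Proposition \ref{p.path}, $p^z=p$ for $s=0$ and $p^z=p'$ for $s=1$. It has the following properties.

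\smallskip
(a) \emph{The function $p^z-p$ is bounded, and $(p^{\g z}-p)(\g M)=(p^z-p)(M)$.} The number of $i$-moves in \eqref{e.rec} is bounded and depends only on the multiplicities. So this follows from \eqref{e.bdd} and \eqref{e.equiv}.

\smallskip
(b) \emph{$p^z$ is a $0$-Pl\"ucker function.} Given $y_1,\dots,y_m$, each $U_j$ is a finite product of matrices $Y_i(a)$. So it is the tropical limit of totally nonnegative unitriangular matrices $u_j$. Attach to $y_j$ the flag of the basis $u_1\cdots u_{j-1}(e_1,\dots,e_d)$, and to $z$ the flag with $v_z^k=e_{d-k+1}\wedge\dots\wedge e_d$. All determinants of these flags, taken in the order $y_1,\dots,y_m,z$, are nonnegative, by the expansion that gave \eqref{e.rec}. Their tropical limit is $p^z$, up to a trivial function. The three-term Pl\"ucker relations give \eqref{e.pl}.

\smallskip
(c) \emph{$p^z(M)=p^{z'}(M)$ if $[z',z]$ misses the support of $M$.} Let $G_j=G^{\kappa^s}([z'+0,z-0];y_j)$. It is a tropical limit of upper triangular matrices. Hence $G_jW_k$ equals $W_kG_j$ plus the constant $B_k(y_j,z)-B_k(y_j,z')$. Its entries $([d],[d])$ and $(\emptyset,\emptyset)$ vanish. Insert $G_1$ on the left of the product defining $p^{z'}(M)$, and move it to the right using Proposition \ref{p.flat}. The result is $p^z(M)$.

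\begin{prop}\label{p.close}
The class $p_s$ of $p^z$ does not depend on $z$. It is a higher lamination with the same periods as $p$.
\end{prop}

\begin{proof}
For a $\Lambda$-arc $[x,y]$ and $z\notin[x,y]$, put
$$E_k(x,y)=B_k(x,y)-p^z(x^ky^{d-k}).$$
By (c) and (a), this is independent of $z$ and is $\G$-invariant. Let $\mu_k^z$ be the masses of $p^z$. Note that $p^z(x^kz^{d-k})=B_k(x,z)$. So for positively ordered $(x,x',y,z)$,
$$0\le\mu_k^z([x,x']\times[y,z])=\mu_k([x,x']\times[y,z])-E_k(x,y)+E_k(x',y).$$
Letting $z\to y$ gives $E_k(x',y)\ge E_k(x,y)$. The boxes $[z,x]\times[y',y]$ give $E_k(x,y')\ge E_k(x,y)$ in the same way. Thus $E_k$ does not decrease when the arc shrinks. Any $\Lambda$-arc can be moved into any other by $\G$, so $E_k$ is constant. Consequently $\mu_k^z=\mu_k$ on all $\Lambda$-boxes, as one sees by subdividing at $z$ if necessary.

By \eqref{e.move} and Proposition \ref{p.reg}, the value of $p^z$ on a balanced combination $F$ therefore depends continuously on the points of its support, also at $z$. By (c), $p^z(F)$ is constant as $z$ ranges over a complementary arc of the support. Let $y$ be an endpoint of this arc. Let $F_n$ be obtained by replacing $y$ with points $y_n\to y$ outside the closure of the arc. Then $p^z(F_n)=p^y(F_n)$ by (c), so $p^z(F)=p^y(F)$. Hence $p^z(F)$ is independent of $z$.

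By (a) and (b) the class is a higher lamination. Lemma \ref{l.per}(1) gives its periods.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.fibre}]
The set in question is closed, and $\|\cdot\|$ is constant on it by Lemma \ref{l.per}(2). So it is compact. Fix $p'$ in it, with a regular representative. We show that $(p,s)\mapsto p_s$ is continuous; it is then a contraction onto $p'$.

The representative of $p$ with $B=B'$ is unique up to a trivial function with constant $f_k$. Such a change adds constants to the $\kappa_i$. This conjugates the matrices $U$ by a diagonal matrix and does not affect the class $p_s$.

Let $p_n\to p$ within the set. Choose representatives converging pointwise on $\Lambda$. Correcting them by trivial functions that tend to zero pointwise, we may assume that they are regular and that $B_n=B=B'$. By Lemma \ref{l.osc}, the difference $p_n(x^kM)-p_n(x'^kM)$ is within $\mu_k([x,x']\times J)$ of $B_k(x,o)-B_k(x',o)$, whenever $J$ contains $o$ and $M$. So the $p_n$ are equicontinuous on $\D^{(3)}$, and converge uniformly on compact sets. By cocompactness, $\sup|\nu_{n,i}-\nu_i|\to0$.

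If also $s_n\to s$, then \eqref{e.bdd} shows that the interpolated densities converge uniformly. By \eqref{e.rec}, so do the functions $p^z$.
\end{proof}

\subsection*{Step 3: Conclusion}
A compact metric space has the \emph{disjoint discs property} if any two maps of the $2$-disc into it can be approximated by maps with disjoint images. We use the following facts from \cite[\S16 and \S24]{Dav}.

\begin{thm}\label{t.edw}
Let $q$ be a continuous surjection with contractible fibres from a closed manifold of dimension at least $5$ onto a finite-dimensional metric space $Y$. Then every map of the $2$-disc to $Y$ can be approximated by maps that factor through $q$. If $Y$ has the disjoint discs property, then $q$ is a uniform limit of homeomorphisms \textup{(}Edwards\textup{)}.
\end{thm}

\begin{proof}[Proof of Theorem \ref{t.ball}]
The periods are continuous and nonnegative on $\calX$, and they do not all vanish at a nonzero point. So the length compactification is the quotient of the ball $\Pp\calX$ obtained by identifying boundary points with proportional periods. For $d=2$ nothing is identified, by Lemma \ref{l.per}(2). Assume $d\ge3$.

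By compactness, some finite sum of periods is positive on $\calL_d\setminus\{0\}$. Its unit level set $\mathsf S\subset\calL_d=\R^N$ is a polyhedral sphere of dimension $N-1\ge15$. Let $q:\mathsf S\to Y\subset\R^{[d-1]\times\G}$ be the period map onto its image, which is the length boundary. Its fibres are contractible by Theorem \ref{t.fibre}. The space $Y$ is the inverse limit of the images of $\mathsf S$ under finitely many periods. These are polyhedra of dimension at most $N-1$ by Theorem \ref{t.lam}(2), so $\dim Y\le N-1$.

We check the disjoint discs property. Let $\Psi(p)\in\R^{5|\chi|}$ list the sum of the double ratios on each edge and the sum of the triple ratios on each triangle. These sums telescope to
\begin{gather*}
B_1(z,x)-B_1(z,y)-B_1(w,x)+B_1(w,y),\\
B_1(x,y)+B_1(y,z)+B_1(z,x)-B_1(y,x)-B_1(z,y)-B_1(x,z).
\end{gather*}
So $\Psi$ is determined by the periods, by Lemma \ref{l.per}(2).

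Write $\Phi=(a,b)$ with $b=\pi(v)$. By Lemma \ref{l.toda}, $L(v)$ depends only on $a$. Hence $\Psi(a,b)=\Psi_1(a)+\Psi_2b$, where $\Psi_1$ is piecewise linear and $\Psi_2$ is linear, of the same rank as the map of sums restricted to $\ker L$. Consider the vectors $v$ that are constant on each edge and on each triangle. They form a space of dimension $5|\chi|$, on which the map of sums is injective. Such a vector lies in $\ker L$ if, at each of the two punctures, the edge values add up to zero and so do the triangle values. Therefore
$$\operatorname{rank}\Psi_2\ge5|\chi|-4\ge6.$$

Given two discs in $Y$, lift them approximately to $\mathsf S$, and approximate the lifts by smooth maps $\phi_1,\phi_2$ into $\R^N\setminus\{0\}$. If $\phi_1(\zeta_1)+(0,b)$ and $\phi_2(\zeta_2)$ have proportional periods, then
$$\Psi_2b=\tau\,\Psi(\phi_2(\zeta_2))-\Psi(\phi_1(\zeta_1))\quad\text{for some }\tau>0.$$
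The right side is a locally Lipschitz function of five real variables. So it misses $\Psi_2b$ for some arbitrarily small $b$. For such $b$, the discs $\phi_1+(0,b)$ and $\phi_2$ have disjoint images in $Y$.

By Theorem \ref{t.edw} we may identify both $\mathsf S$ and $Y$ with the round sphere, and $q$ is a uniform limit of homeomorphisms $h_n$. The maps $h_{n+1}h_n^{-1}$ tend to the identity. The homeomorphism group of a closed manifold is locally contractible \cite{EK}. So there is a path of homeomorphisms $h_r$, $r\in[0,1)$, converging uniformly to $h_1=q$.

The map $r\theta\mapsto r\,h_r(\theta)$ is a continuous surjection of the closed unit ball onto itself. It preserves the open ball and is injective there, and it equals $q$ on the boundary. It therefore identifies the length compactification with the closed ball.
\end{proof}

\section{A counterexample to length rigidity}\label{s.counter}

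The example is a tropical form of bulging along a separating curve.

\begin{proof}[Proof of Proposition \ref{p.counter}]
Fix an oriented separating simple closed geodesic $\beta$, and a concave function $\phi$ on $\{0,\dots,d\}$ with $\phi(0)=\phi(d)=0$. Put $\phi^*(k)=\phi(d-k)$. For an arc $I$ cut off by a lift of $\beta$, let $\phi_I=\phi$ if $I$ is on the left of the lift, and $\phi_I=\phi^*$ otherwise. Fix a base point $o$ outside the lifts and set
$$p_o(M)=\sum_I\Big(\phi_I(M(I))-\sum_{x\in I}\phi_I(M(x))\Big).$$
Here $I$ runs over the arcs cut off by the lifts on the side away from $o$, and $M(I)$ is the number of elements of $M$ in $I$. Only finitely many terms are nonzero, and $p_o$ is regular.

Moving $o$ across a lift changes $p_o$ by a trivial function, so the class is $\G$-invariant. For cyclically ordered $(x,y,z,w)$, a lift contributes to $[x,y|z,w]_S$ only if it separates $\{x,w\}$ from $\{y,z\}$. The contribution is then $\alpha_{k+1}\phi\ge0$, where $k$ is the number of elements of $S$ on its left. Since the lifts are disjoint, one of $[x,y|z,w]_S$ and $[y,z|w,x]_S$ vanishes. So $p_o$ is a higher lamination, and its cross ratios determine $\phi$.

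We have $p_o(\g M)=p_{\g^{-1}o}(M)$. It follows that $\omega_k(\g)$ is a sum over the crossings of the closed geodesic of $\g$ with $\beta$. A crossing towards the left contributes $\phi(k)$, and one towards the right contributes $\phi^*(k)$. As $\beta$ separates, the two kinds are equally many, and
$$\omega_k(\g)=\tfrac12\,i(\g,\beta)\,\big(\phi(k)+\phi^*(k)\big).$$
So $\phi$ and $\phi^*$ give the same periods. For $d\ge3$, the function with $\phi(k)=d-k$ for $k\ge1$ satisfies $\phi\ne\phi^*$.
\end{proof}

\end{document}
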